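# Compactness and flexibility of Steklov isospectral flat surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all compact surfaces with boundary on which every Steklov isospectral family of flat metrics is $C^\infty$-compact. They are the spheres with holes, the Möbius band and the one-holed torus. We also show that a single Steklov spectrum occurs on every surface with $n$ boundary components other than the disc. Finally, we construct infinite-dimensional families of isospectral, non-congruent, strictly convex plane domains.

## 1. Introduction

Surfaces are smooth, compact and connected, and need not be orientable. The Steklov spectrum $0=\sigma_0<\sigma_1\le\cdots$ of a Riemannian surface with boundary is the spectrum, with multiplicities, of its Dirichlet-to-Neumann operator $\Lambda$. It depends only on the conformal structure and the boundary line element. These data determine exactly one flat metric, through a linear Dirichlet problem for the conformal factor.

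As in [JW2], a family of flat surfaces is *compact* if every sequence in it has a subsequence that, after pull-back by diffeomorphisms, converges in $C^\infty$ to a smooth metric.

**Previous results.** For flat discs, Edward [E] proved $H^s$-compactness of isospectral families for $s<5/2$, and Jollivet and Sharafutdinov [JS1] proved $C^\infty$-compactness. Jin and Wang proved it for flat annuli [JW1], and then for all plane domains [JW2, Theorem 1.1], answering [CGGS, Open Question 8.5]. For general flat surfaces of genus zero they need a bound on the boundary length of the hyperbolic representative [JW2, Theorem 1.3]. Wentworth [W] treated genus-zero hyperbolic surfaces with geodesic boundary.

In the other direction, Sunada's method gives isospectral flat surfaces [GHW]. Hu, Shi and Tang [HST] used it to obtain pairs of isospectral strictly convex analytic plane domains.

**New results.**

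**Theorem A.** *Let $\Sigma$ be a surface with non-empty boundary. Every Steklov isospectral family of flat metrics on $\Sigma$ is compact if and only if $\Sigma$ is a sphere with $n\ge1$ holes, a Möbius band, or a torus with one hole.*

The spectrum determines the number and lengths of the boundary components [GPPS, Theorem 1.7]. So Theorem A contains the main theorem of [JW2] and removes the extra hypothesis from its genus-zero theorem. It also settles every other topological type.

**Theorem B.** *For each $n\ge1$ there is one sequence that is the Steklov spectrum of some flat metric on every surface with $n$ boundary components, except the disc.*

Thus the spectrum does not bound the genus. It does not determine orientability either, which answers a question raised in [GPPS]. The exception is necessary, by Lemma 2.2.

The last result shows that compactness for plane domains cannot be improved to finiteness, or even to finite dimensionality.

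**Theorem C.** *Every $C^\infty$ neighbourhood of the unit disc contains a continuous family of strictly convex plane domains with real-analytic boundary, indexed by an open ball of real $\ell^\infty$, which are pairwise non-congruent and have the same Steklov spectrum.*

**Method.** We cap the boundary circles by discs glued along arclength, and express $\Lambda$ through the Green function of the closed surface. The spectrum bounds the regular part of this function, which leads to compactness.

When the caps are small, the eigenvalues come in close pairs. To leading order, the midpoint of a pair is governed by the modulus of one Taylor coefficient associated with the cap. Its gap is governed by a diagonal Grunsky coefficient. We prescribe the midpoints using the moduli, and the gaps using the phases of the odd coefficients. Infinitely many phases remain free.

Filling in holes was used in [JW2], and our use of Jensen's inequality follows [JS2, JW2]. Lemma 2.2 is due to Edward and Wu [EW] for the disc; see [GG, KK] for related formulas in higher genus. That small handles change $\Lambda$ only slightly is known; see [K].

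## 2. Caps and the Green function

Let $\mathcal D$ be the disjoint union of $n$ closed unit discs, and let $\Gamma=\partial\mathcal D$, with measure $d\theta/2\pi$. Let $X$ be a closed surface with a conformal structure. A *system of caps* is a smooth conformal embedding $F=(F_1,\dots,F_n):\mathcal D\to X$. Given numbers $\rho_j>0$, give $\Sigma=X\setminus F(\operatorname{int}\mathcal D)$ the conformal flat metric with line element $\rho_j\,d\theta$ at $F_j(e^{i\theta})$.

Every flat surface with boundary arises in this way. Let $s$ be arclength on a boundary component of length $2\pi\rho_j$. By Borel's lemma, $e^{\pm is/\rho_j}$ extends to a collar coordinate $z$, with $|z|\ge1$, such that $\bar\partial z$ vanishes to infinite order on the boundary. Attaching the unit disc in this coordinate gives a smooth conformal structure.

We identify $\partial\Sigma$ with $\Gamma$ and use the following notation.

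- $\rho$ is the function equal to $\rho_j$ on the $j$th circle.
- $e_{jk}$ equals $e^{ik\theta}$ on the $j$th circle and $0$ elsewhere.
- $N=|\partial_\theta|$ and $\Lambda_0=N/\rho$. We set $N^{-1}=0$ on locally constant functions.
- $\Pi$ is the orthogonal projection onto locally constant functions, and $P$ is the one onto functions of total mean zero.

It is standard that $S=\Lambda-\Lambda_0$ is smoothing [GPPS]. We identify a kernel on $\Gamma\times\Gamma$ with its integral operator.

Let $G$ be a symmetric Green function of a conformal metric on $X$, so that $-\Delta_xG=2\pi(\delta_y-1/\operatorname{Area}X)$. The kernel
$$H(z,w)=G(F_j(z),F_{j'}(w))+\mathbf 1_{j=j'}\log|z-w|$$
is smooth on $\mathcal D\times\mathcal D$. Write $H\sim H'$ if the difference has the form $m(z)+m(w)$. For a base point $o$, put
$$H^o(z,w)=H(z,w)-H(z,o)-H(o,w)+H(o,o).$$
Both $H^o$ and $PHP$ depend only on the class of $H$. Since $\Delta_zH$ is independent of $w$, the kernel $H^o$ is harmonic in each variable.

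Extend $u\in C^\infty(\Gamma)$ harmonically to $\Sigma$ and to the caps. Minus the Laplacian of the extension is the measure $(\rho\Lambda+N)u\,d\theta$. The kernel $-\log|z-w|$ on a circle represents $\frac12N^{-1}$. Green's formula therefore gives
$$(\rho\Lambda+N)^{-1}=\tfrac12N^{-1}+PHP\qquad\text{on }\operatorname{ran}P.\tag{2.1}$$

**Lemma 2.1.** *The spectrum determines $\operatorname{Tr}(\Lambda^m-\Lambda_0^m)$ for every integer $m\ge1$. If $n=1$ and $\rho=1$, the Fredholm determinant $\mathfrak d=\det(N^{-1}\Lambda)$ on $\operatorname{ran}P$ equals $\prod_{k\ge1}\sigma_k/\lceil k/2\rceil$.*

*Proof.* Let $\lambda_k(t)$ be the ordered eigenvalues of $\Lambda_t=\Lambda_0+tS$, for $0\le t\le1$. They are Lipschitz, and for almost every $t$ we have $\lambda_k'=\langle S\varphi_k,\varphi_k\rangle$ in a suitable orthonormal eigenbasis. Thus
$$\operatorname{Tr}(\Lambda_t^{m-1}S)=\sum_k\lambda_k^{m-1}\lambda_k'.$$
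The sum of the absolute values is bounded by a trace norm, so we may integrate termwise. This gives $\operatorname{Tr}(\Lambda^m-\Lambda_0^m)=\sum_k(\sigma_k^m-\lambda_k(0)^m)$, and the $\lambda_k(0)$ depend only on the boundary lengths. The same calculation with $m=0$ on $\operatorname{ran}P$ gives $\log\mathfrak d$. ∎

**Lemma 2.2.** *Let $n=1$ and $\rho=1$, and put $T=N^{-1/2}\Lambda N^{-1/2}$ on $\operatorname{ran}P$. If $X$ is a sphere, then $\mathfrak d=1$. If $X$ is a flat torus of area one, lift $F$ to a holomorphic map into $\mathbb C$ with $F(0)=0$. Then*
$$\mathfrak d=\det\bigl(1+K(1+T)\bigr)>1,$$
*where $K$ has kernel $2\pi\operatorname{Re}\bigl(N^{1/2}F(z)\,\overline{N^{1/2}F(w)}\bigr)$.*

*Proof.* On the torus, $\partial_x\partial_{\bar y}G=-\pi/2$ off the diagonal. With $o=0$ we get
$$\partial_z\partial_{\bar w}H^o=-\tfrac\pi2F'(z)\overline{F'(w)}.\tag{2.2}$$
Hence $H^o+\pi\operatorname{Re}(F(z)\overline{F(w)})$ is the real part of a holomorphic function of $(z,w)$. On the sphere the mixed derivative vanishes, so the same holds for $H^o$ itself, and we put $K=0$.

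By (2.1), $2(1+T)^{-1}=1+Y-K$, where $Y$ is smoothing and anticommutes with $\mathcal J=\operatorname{sgn}(-i\partial_\theta)$, while $K$ commutes with $\mathcal J$. Thus
$$2T(1+T)^{-1}=1-Y+K=\mathcal J(1+Y+K)\mathcal J.$$
It follows that
$$\det T=\frac{\det(1+Y+K)}{\det(1+Y-K)}=\det\bigl(1+K(1+T)\bigr).$$
On the torus $K$ is non-negative and non-zero, and $1+T$ is positive, so this exceeds $1$. ∎

## 3. Compactness

In this section "bounded" means bounded uniformly over an isospectral family. We label the boundary components so that $\rho$ is fixed, and take $o$ to be the centre of the first disc.

**Proposition 3.1.** *For an isospectral family of orientable surfaces, of any genera, the kernels of $S$ are bounded in $C^\infty(\Gamma^2)$ and the kernels $H^o$ are bounded in $C^\infty(\mathcal D^2)$.*

*Proof.* Let $e$ be $e_{jk}$ normalized in $L^2(ds)$, let $U$ be its harmonic extension to $\Sigma$, and put $\omega=|k|/\rho_j$. By Stokes' theorem,
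$$\langle\Lambda e,e\rangle=\int_\Sigma|\nabla U|^2\ge\Bigl|\int_\Sigma dU\wedge d\bar U\Bigr|=\omega.\tag{3.1}$$
So $y=\|\Lambda e\|^2$ satisfies $\|Se\|^2\le y-\omega^2$. Jensen's inequality gives
$$\langle\Lambda^{2m}e,e\rangle-\omega^{2m}\ge y^m-\omega^{2m}\ge\omega^{2m-2}\|Se\|^2.$$
Summing over the basis,
$$\|S\Lambda_0^{m-1}\|_{HS}^2\le\operatorname{Tr}(\Lambda^{2m}-\Lambda_0^{2m})\qquad(m\ge1).$$
Since $S$ is self-adjoint, Lemma 2.1 proves the first claim.

On $\operatorname{ran}P$, put $\mathcal N=\rho\Lambda+N$ and $\mathcal N_0=2N+\Pi$. Then $\mathcal N\ge\sigma_1\min\rho$, and $S'=\mathcal N-\mathcal N_0$ has a bounded smooth kernel. By (2.1) and the resolvent identity,
$$PHP=\Pi-\mathcal N_0^{-1}S'\mathcal N_0^{-1}+\mathcal N_0^{-1}S'\mathcal N^{-1}S'\mathcal N_0^{-1}.$$
So the kernel of $PHP$ is bounded in $C^\infty(\Gamma^2)$. It is equivalent to $H$, so $H^{o'}$ is bounded there for a fixed $o'\in\Gamma$. Harmonic extension in each variable bounds $H^{o'}$ in $C^\infty(\mathcal D^2)$. Finally, $H^o=(H^{o'})^o$. ∎

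In the next two cases we find a subsequence along which $X$ converges and $F$ converges in $C^\infty$ to an embedding. This suffices. The complements of the caps can then be identified so that their conformal structures and boundary line elements converge smoothly. Elliptic estimates for the Dirichlet problem give convergence of the flat metrics.

### 3.1. Spheres with holes

Take $X=\widehat{\mathbb C}$ and the $F_j$ holomorphic. Normalize by a Möbius map so that $F_1(z)=1/z+O(z)$. Put $\psi_1(z)=z$ and $\psi_j=1$ for $j\ge2$, and define
$$J(z,w)=\psi_j(z)\psi_{j'}(w)\,\frac{F_j(z)-F_{j'}(w)}{(z-w)^{\mathbf 1_{j=j'}}}.$$
This function is smooth and nowhere zero on $\mathcal D^2$, and holomorphic in the interior. Moreover $J(z,o)=-1$.

Since $G\sim-\log|x-y|$, we have $H^o=-\log|J|$. By Proposition 3.1 and the Cauchy–Riemann equations, $J$ is bounded in $C^\infty$ and bounded away from zero.

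The derivative $\partial_wJ(z,o)$ equals $F_1(z)-1/z$ on the first disc and $F_j(z)$ on the others. So a subsequence of the maps $F$ converges in $C^\infty$. The limiting $J$ has no zeros, which says precisely that the limit is an embedding.

### 3.2. The one-holed torus

Normalize $X$ and $F$ as in Lemma 2.2. Differentiate (2.2) equally often in $z$ and $\bar w$, and set $w=z$. This bounds $F$ in $C^\infty$, so we may assume that $F$ converges.

The limit is not constant. Otherwise $K\to0$ in trace norm while $T$ stays bounded, so $\mathfrak d\to1$. But $\mathfrak d$ is a fixed number greater than $1$.

By Hurwitz's theorem, $|F'(0)|$ is bounded below. By Koebe's theorem, the lifted open cap contains a fixed disc about $0$. This disc embeds in $X$, so by Mahler's criterion a subsequence of the lattices converges. For the mean-zero Green functions, $G+\log\operatorname{dist}_X$ is then bounded.

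It follows that $H(z,0)$ is bounded for $|z|=1$. Its Laplacian is $2\pi|F'|^2$, so it is bounded on the whole disc. Together with the bound on $H^o$, this bounds $H$. Hence
$$\operatorname{dist}_X(F(z),F(w))\ge c|z-w|$$
with a uniform $c>0$, and the limit is an embedding.

### 3.3. The Möbius band

Rescale so that $\rho=1$. Conformally, the band is the quotient of $(\mathbb R/2\pi\mathbb Z)\times[-l,l]$ by $(\vartheta,y)\mapsto(\vartheta+\pi,-y)$. Write its boundary line element as $d\theta=d\vartheta/a(\vartheta)$, and put $q=e^{-2l}$.

Separation of variables gives $\Lambda=\Lambda_a+aR$. Here $\Lambda_a=a|\partial_\vartheta|$ is the Dirichlet-to-Neumann operator of a flat disc, $R1=0$, and
$$Re^{\pm ik\vartheta}=r_ke^{\pm ik\vartheta},\qquad k+r_k=k\,\frac{1-(-q)^k}{1+(-q)^k}\quad(k\ge1).$$
On functions modulo constants, $N^{-1}\Lambda=(N^{-1}\Lambda_a)(1+|\partial_\vartheta|^{-1}R)$. Lemma 2.2 and Gauss's product identity give
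$$\mathfrak d=\prod_{k\ge1}\Bigl(\frac{1-(-q)^k}{1+(-q)^k}\Bigr)^2=\Bigl(\sum_{m\in\mathbb Z}q^{m^2}\Bigr)^2.$$
So the spectrum fixes $q$, and hence $R$. It remains to bound $\log a$ in $C^\infty$.

Logarithmic differentiation of Euler's identity $\prod_{k\text{ odd}}(1-q^k)^{-1}=\prod_{k\ge1}(1+q^k)$ yields
$$\operatorname{Tr}R=4\sum_{k\ge1\text{ odd}}\frac{kq^k}{1+q^k}>0.$$
Consider the spectral invariant
$$\operatorname{Tr}(\Lambda-N)=\operatorname{Tr}(\Lambda_a-N)+\frac{\operatorname{Tr}R}{2\pi}\int a\,d\vartheta.$$
Both terms on the right are non-negative, the first by (3.1). So both are bounded. We also have Edward's formula
$$\operatorname{Tr}(\Lambda_a-N)=\frac16+\frac1{12\pi}\int\Bigl(\frac{a'^2}a-a\Bigr)d\vartheta.$$
To verify it, recall that the off-diagonal kernel of $N$ with respect to $d\theta$ is $-1/(4\pi\sin^2\frac{\theta-\theta'}2)$. The kernel of $\Lambda_a-N$ therefore has diagonal value $-(2\{\vartheta,\theta\}+a^2-1)/12\pi$, where the braces denote the Schwarzian derivative. Now integrate.

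Thus $\int a$ and $\int a'^2/a$ are bounded. Since $\int1/a=2\pi$, the Cauchy–Schwarz inequality bounds $\int|a'/a|$, and $a=1$ somewhere. So $\log a$ is bounded and $a$ is bounded in $H^1$.

Suppose that $a$ is bounded in $H^{\max(1,m-1/2)}$, where $m\ge1$. Multiplication by $a$ is then bounded on $H^s$ for $|s|\le m-\frac12$. In the identity
$$\operatorname{Tr}(\Lambda^{2m}-\Lambda_a^{2m})=\sum_{i=0}^{2m-1}\operatorname{Tr}\bigl(R\,\Lambda_a^{2m-1-i}\Lambda^ia\bigr),$$
the operators following the fixed smoothing operator $R$ are bounded from $H^{m-1/2}$ to $H^{1/2-m}$. So this trace is bounded, and hence so is $\operatorname{Tr}(\Lambda_a^{2m}-N^{2m})$. By [JS1, Theorem 1.1],
$$\operatorname{Tr}(\Lambda_a^{2m}-N^{2m})\ge c_m\sum_{k>m}k^{2m+1}\bigl|\widehat{a^m}(k)\bigr|^2,$$
with $c_m>0$ independent of $a$. Thus $a^m$ is bounded in $H^{m+1/2}$. So is $a$, since it is bounded above and away from zero. Induction on $m$ completes the proof of the "if" part of Theorem A.

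## 4. Prescribing the whole spectrum

Let $M>0$. An *$M$-marked surface* is a closed conformal surface $X$ with disjoint conformal charts $U_1,\dots,U_n$, each identified with the open unit disc, such that
$$G(x,y)\sim-\mathbf 1_{j=j'}\log|x-y|+E_{jj'}(x,y),\qquad x\in U_j,\ y\in U_{j'}.$$
Here $E$ must be real, symmetric and harmonic in each variable, with $|E|\le M$. When $n=1$ we also require
$$\gamma:=-\partial_x\partial_{\bar y}E(0,0)\ge1/M.$$
From now on, fix $\rho_j=1+(j-1)\sqrt2/(2n)\in[1,2]$.

**Proposition 4.1.** *For every $n$ and $M$ there is one sequence such that every $M$-marked surface with $n$ charts has caps $F_j$, with images in $U_j$, whose complement has that sequence as its Steklov spectrum.*

We treat three cases together. The first two prove the proposition, and the third will prove Theorem C. In the table, $\varepsilon>0$ is small and $t_j$ is near $1$.

| Case | Surface | $\alpha$ | $\kappa$ | $\delta_j$ |
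|---|---|---|---|---|
| I | $M$-marked, $n\ge2$ | $0$ | $\varepsilon$ | $\varepsilon^{-1}e^{-t_j/\varepsilon}$ |
| II | $M$-marked, $n=1$ | $1$ | $\varepsilon$ | $t_1\sqrt{\varepsilon/\gamma}$ |
| III | $\widehat{\mathbb C}$, $n=1$, $U_1$ the unit disc, $E=0$ | $-1$ | $\varepsilon^2$ | $1$ |

### 4.1. The caps

Fix $r\ge3$ so large that
$$2\sum_{m\ge m_0+2}(m+1)\Bigl(\frac{m_0(2m-m_0)}{m^2}\Bigr)^r\le\frac12\qquad\text{for }m_0=1,3.\tag{4.1}$$
This is possible by dominated convergence. We shall choose $\tau>0$ small, and finally $\varepsilon$.

Our parameter is $p=(t,u,v)\in\mathbb R^n\times(\ell^\infty)^n\times(\ell^\infty)^n$, near $p_0=(\mathbf 1,0,0)$. Set
$$h^j(z)=\sum_{m\ge1}h^j_mz^m,\qquad h^j_m=i\tau m^{-r}e^{u^j_m+iv^j_m},$$
$$f^j(z)=z(1+\alpha h^j(z))^{1/\alpha},\qquad F_j(z)=\delta_jf^j(\varepsilon z)\in U_j.$$
For $\alpha=0$, read $f^j=ze^{h^j}$. We often omit $j$. Write $f=\sum f_kz^k$, and define the Grunsky coefficients by
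$$L(z,w)=\log\frac{f(z)-f(w)}{z-w}=\sum_{k,l\ge0}L_{kl}z^kw^l.$$

We also allow $p$ to lie in the complex ball $\mathcal B$ of radius $1/10$ about $p_0$, in the supremum norm. There, the conjugate of a coefficient $c$ is to be read as the holomorphic function $c^*(p)=\overline{c(\bar p)}$. Likewise $|c|^2$ means $cc^*$, and $|c|$ means its principal square root. A bounded map into $\ell^\infty$ with holomorphic coordinates is holomorphic, so Cauchy's estimates will turn uniform bounds into derivative bounds.

Multiplication of power series is bounded for the norm $\sup(1+k+l)^r|c_{kl}|$. Indeed, in each term of a convolution one factor has at least half the total degree, and the weights $(1+k+l)^{-r}$ are summable. The map
$$\sum g_mz^m\longmapsto\frac{zg(z)-wg(w)}{z-w}=\sum g_{k+l}z^kw^l$$
preserves this norm. Hence, for small $\tau$, the function $f$ is univalent, $L$ is analytic in $h$ in this norm, and $L_{kl}=O((1+k+l)^{-r})$.

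Expand $f/z=1+h+\frac{1-\alpha}2h^2+\cdots$, and then expand the logarithm. The coefficient of $z^kw^k$ in $(\sum h_{i+l}z^iw^l)^2$ is $\sum_{m+m'=2k}(\min(m,m')+1)h_mh_{m'}$. Therefore
$$L_{kk}=h_{2k}-\frac12\sum_{\substack{m+m'=2k\\ m,m'\ge1}}\bigl(\min(m,m')+\alpha\bigr)h_mh_{m'}+O(\tau^3k^{-r})\tag{4.2}$$
on $\mathcal B$, with a constant depending only on $r$. In particular $L_{kk}=h_{2k}(1+O(\tau))$, so $|L_{kk}|$ is holomorphic on $\mathcal B$. We also have the exact identities
$$L_{k0}=h_k\ \ \text{(I)},\qquad f_1=1,\ f_{k+1}=h_k\ \ \text{(II)},\qquad L_{k1}=h_{k+1}\ \ \text{(III)}.\tag{4.3}$$
The last follows from $\partial_wL(z,0)=1/z-1/f(z)$.

### 4.2. The model map

Let $Z_0=\operatorname{ran}(P\Pi)$, a space of dimension $n-1$. Write $[x_j]$ for the compression of the diagonal matrix $\operatorname{diag}(x_j)$ to $Z_0$. In Case I put
$$w_j(t)=\bigl\langle[t_{j'}]^{-1}Pe_{j0},Pe_{j0}\bigr\rangle,$$
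which is positive for real $t$. For $k\ge1$ define
$$A_{jk}=\tfrac12|L^j_{kk}|,\qquad B_{jk}=\begin{cases}\frac14w_j(t)|h^j_k|^2&\text{(I)},\\[2pt] t_1^2|f_k|^2&\text{(II)},\\[2pt] \frac{k+1}{2(k-1)}|h_{k+1}|^2&\text{(III), }k\ge2.\end{cases}$$
Denote their values at $p_0$ by $A^0_{jk}$ and $B^0_{jk}$. For fixed small $\tau$, these are comparable to $k^{-r}$ and $k^{-2r}$ respectively.

Let $s_1,\dots,s_{n-1}$ be the critical points of $\prod_j(s-y_j)$, where $y_j=1/\rho_j$. They are distinct, positive, and different from the $y_j$. Put
$$\Theta_i(t)=\det[y_j-s_it_j]=\frac1n\sum_j\prod_{j'\ne j}(y_{j'}-s_it_{j'}).$$
Define a bounded holomorphic map $\Phi:\mathcal B\to\ell^\infty$ by listing the coordinates
$$\Phi=\bigl(A_{jk}/A^0_{jk}-1,\ \ B_{jk}/B^0_{jk}-1,\ \ \Theta_i\bigr).$$
In Case III there is no $B$-coordinate with $k=1$. Note that $\Phi(p_0)=0$ and that $\Phi$ does not depend on $X$.

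**Lemma 4.2.** *For small $\tau$, the real linear map $d\Phi(p_0)$ has a bounded right inverse $Q$. In Case III we can take its range inside $\{v_4=v_6=\cdots=0\}$.*

*Proof.* The system is triangular: $\Theta$ depends only on $t$, and $B$ only on $(t,u)$. We choose the variations of $t$, $u$ and $v$ in that order.

*The variation of $t$.* In Case I, the matrix $\partial\Theta_i/\partial t_j$ equals $(y_j-s_i)^{-2}$ up to non-zero row factors. So does the Jacobian $\partial s_i/\partial y_j$, as one sees by differentiating $\sum_j(y_j-s_i)^{-1}=0$. This Jacobian has rank $n-1$, because simple roots are local coordinates on monic polynomials and differentiation of polynomials is a submersion onto those with the appropriate leading term. So $t$ controls $\Theta$. In Case II, $t_1$ controls $B_{11}=t_1^2$.

*The variation of $u$.* By (4.3), each remaining $B$-coordinate is controlled by its own $u^j_m$, with derivative $2$. In Case III this leaves $u_2$ free, and it controls $A_{11}=\frac12|h_2|$.

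*The variation of $v$.* By (4.2) and Cauchy's estimate, the $v$-derivative of $(\log A_k)_k$ at $p_0$ is $\tau\mathcal T+O(\tau^2)$ in operator norm, where
$$(\mathcal Tv)_k=\frac12\sum_{m+m'=2k}c_{mm'}(v_m+v_{m'}-v_{2k}),\qquad c_{mm'}=\bigl(\min(m,m')+\alpha\bigr)\Bigl(\frac1m+\frac1{m'}\Bigr)^r.$$
The operator $\mathcal T$ is bounded on $\ell^\infty$. It suffices to find a bounded right inverse for it, omitting the row $k=1$ in Case III.

Put $m_0=1$ in Cases I and II, and $m_0=3$ in Case III, where $c_{1m}=0$. If $v$ is supported on odd indices, then
$$(\mathcal Tv)_k=\sum_{\substack{m\text{ odd}\\ m_0\le m\le2k-m_0}}c_{m,2k-m}\,v_m.$$
Row $k=m_0$ determines $v_{m_0}$. Move its contribution to the other side in all later rows.

In row $k>m_0$, the coefficient of $v_{2k-m_0}$ is at least $m_0^{-r}$. For $m_0<m\le k$,
$$\frac{c_{m,2k-m}}{c_{m_0,2k-m_0}}\le(m+1)\Bigl(\frac{m_0(2k-m_0)}{m(2k-m)}\Bigr)^r\le(m+1)\Bigl(\frac{m_0(2m-m_0)}{m^2}\Bigr)^r.$$
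By (4.1), the other coefficients in that row sum to at most half the coefficient of $v_{2k-m_0}$. A Neumann series therefore solves these rows boundedly.

In Case III, first solve row $k=2$ using $v_2$, whose coefficient is $c_{22}=1$. Odd indices do not affect that row. ∎

Fix such a $\tau$. From now on constants depend only on $n,M,r,\tau$. The symbol $o(\cdot)$ refers to $\varepsilon\to0$, uniformly in $k$, $p\in\mathcal B$, $\sigma$ and $X$.

### 4.3. Reduction to finite matrices

For real $p$ we have $H\sim\mathbf 1_{j=j'}\log\frac1{\varepsilon\delta_j}+V(\varepsilon z,\varepsilon w)$, where
$$V(z,w)=-\mathbf 1_{j=j'}\operatorname{Re}L^j(z,w)+E_{jj'}\bigl(\delta_jf^j(z),\delta_{j'}f^{j'}(w)\bigr).$$
Since $V$ is harmonic in each variable, the kernel $V(\varepsilon z,\varepsilon w)$ represents $\varepsilon^NV\varepsilon^N$.

The matrix entries $V_{jk,j'l}=\langle Ve_{j'l},e_{jk}\rangle$ extend holomorphically to $\mathcal B$. For $k,l\ge0$, the first term of $V$ contributes $-\frac12L_{kl}$ at position $(k,-l)$ and its conjugate at $(-k,l)$. It contributes nothing elsewhere.

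For the second term, expand $E$ in powers of $x$ or $\bar x$, and of $y$ or $\bar y$. The coefficients have modulus at most $M$, and the $m$th power of $f$ has norm at most $C^m$. Put $\delta=\max|\delta_j|$, which tends to zero in Cases I and II. The second term then contributes
$$O\bigl(\delta^\nu(1+|k|)^{-r}(1+|l|)^{-r}\bigr)\tag{4.4}$$
to $V_{jk,j'l}$, where $\nu$ is the number of non-zero indices among $k,l$. In Case II the same expansion gives
$$V_{1k,1k}=-\gamma\delta_1^2|f_k|^2+O(\delta^3k^{-2r})\qquad(k\ge1).\tag{4.5}$$
In all cases $V$ is bounded from $\ell^1$ to $\ell^\infty$ on Fourier coefficients. Its rows and columns of index $\pm k$ are $O(k^{-r})$ in the supremum norm.

Let $\sigma>0$, and substitute $\mu=(\sigma\rho+N)\varphi$ in the equation $\Lambda\varphi=\sigma\varphi$. By (2.1), that equation is equivalent to
$$\mu=P\mu,\qquad D(\sigma)\mu=P\varepsilon^NV\varepsilon^N\mu.\tag{4.6}$$
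Here $D(\sigma)$ acts on $e_{j,\pm k}$ for $k\ge1$, and on $Z_0$, respectively by
$$d_{jk}(\sigma)=\frac1{\sigma\rho_j+k}-\frac1{2k},\qquad D_0(\sigma)=\Bigl[\frac1{\sigma\rho_j}-\frac{t_j}\varepsilon\Bigr].$$

The ratios $\rho_j/\rho_{j'}$, for $j\ne j'$, are quadratic irrationals. By Liouville's inequality there is $c_0>0$ such that the intervals
$$I_0=(0,\tfrac14],\qquad I_{jk}=\{\sigma:|\sigma-k/\rho_j|\le c_0/k\}\quad(k\ge1)$$
are pairwise disjoint. Put $Z=Z_0$ for $\sigma\in I_0$, put $Z=\operatorname{span}(e_{jk},e_{j,-k})$ for $\sigma\in I_{jk}$, and put $Z=0$ otherwise. Let $P_Z$ be the orthogonal projection onto $Z$, and set
$$\mathcal R(\sigma)=\varepsilon^{2N}D(\sigma)^{-1}(P-P_Z).$$

For $\sigma\notin I_{jl}$ we have $1/d_{jl}=O(l^3)$ and $(1/d_{jl})'=O(l^4)$. For $\sigma\ge\frac14$ we have
$$D_0^{-1}=-\varepsilon[t_j]^{-1}+O(\varepsilon^2),\qquad(D_0^{-1})'=O(\varepsilon^2).\tag{4.7}$$
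Thus, as maps from $\ell^\infty$ to $\ell^1$,
$$\mathcal R=O(\kappa),\qquad\partial_\sigma\mathcal R=O(\varepsilon^2).$$
The non-zero frequencies contribute only $O(\varepsilon^2)$ to $\mathcal R$. For small $\varepsilon$ we can therefore define
$$W(\sigma)=V(1-\mathcal RV)^{-1}=V+V\mathcal RV+\cdots.$$

The component of (4.6) orthogonal to $Z$ says that $\varepsilon^N\mu=(1-\mathcal RV)^{-1}\varepsilon^NP_Z\mu$. For any prescribed $P_Z\mu$ this has a unique solution. It is smooth, because $\varepsilon^{-N}\mathcal R$ is smoothing. Consequently:

> For real $p$, the multiplicity of $\sigma$ as a Steklov eigenvalue is the nullity of $P_Z(D-\varepsilon^NW\varepsilon^N)P_Z$ on $Z$.

In particular, there are no positive eigenvalues outside the intervals.

For $\sigma\in I_{jk}$, put $a=W_{jk,j(-k)}$ and $b=W_{jk,jk}$. For real $p$, the operator $W$ is self-adjoint and commutes with complex conjugation. Its block on $Z$ is therefore $\left(\begin{smallmatrix}b&a\\ \bar a&b\end{smallmatrix}\right)$, with $b$ real. So the eigenvalues in $I_{jk}$ are the roots of the two equations
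$$d_{jk}(\sigma)=\varepsilon^{2k}\bigl(b(\sigma)\pm|a(\sigma)|\bigr).\tag{4.8}$$

**Lemma 4.3.** *For $p\in\mathcal B$ and $\sigma\in I_{jk}$,*
$$a=-\tfrac12L^j_{kk}+o(k^{-r}),\qquad b=O(\kappa k^{-2r}),\qquad\partial_\sigma a,\ \partial_\sigma b=O(\varepsilon^2k^{-2r}).$$
*If moreover $\sigma-k/\rho_j=O(\varepsilon^2)$, then, except for $k=1$ in Case III,*
$$b=-\kappa B_{jk}+o(\kappa k^{-2r}).$$

*Proof.* By the bounds on the rows and columns of $V$, the entries of $V\mathcal RV$ in this block are $O(\kappa k^{-2r})$. The later terms of the series sum to $O(\kappa^2k^{-2r})$. Together with (4.4) and $\partial_\sigma W=W(\partial_\sigma\mathcal R)W$, this proves the first line. It remains to identify the leading term of $b$.

In Case I, $\delta$ is smaller than any power of $\varepsilon$, so $V_{jk,jk}$ is negligible. So are the non-zero frequencies in $\mathcal R$. By (4.3) and (4.4),
$$V_{jk,j'0}=-\tfrac12\mathbf 1_{j=j'}h^j_k+O(\delta k^{-r}).$$
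Now (4.7) gives the leading term $-\frac\varepsilon4w_j(t)|h^j_k|^2$.

In Case II, $Z_0=0$, so $\mathcal R=O(\varepsilon^2)$. The claim follows from (4.5).

In Case III, $V_{1k,1k}=0$ and $Z_0=0$. The frequencies $|l|\ge2$ in $\mathcal R$ contribute $O(\varepsilon^4k^{-2r})$, and $l=1$ contributes nothing. The frequency $l=-1$ contributes
$$\frac{\varepsilon^2|L_{k1}|^2}{4d_{11}(\sigma)}=-\varepsilon^2\frac{\sigma+1}{2(\sigma-1)}|h_{k+1}|^2.$$
This has the required form. ∎

We can now count eigenvalues, for real $p$ and small $\varepsilon$. On $I_{jk}$ we have $d_{jk}'\le-ck^{-2}$. By Lemma 4.3, the difference of the two sides of (4.8) is strictly decreasing for each sign. It has opposite signs at the two endpoints, where $|d_{jk}|\ge ck^{-3}$. So *each $I_{jk}$ contains exactly two eigenvalues*, counted with multiplicity.

On $I_0$ we have $D_0'\le-8$ and $\partial_\sigma W=O(\varepsilon^2)$. The Hermitian matrix $D_0-P_ZWP_Z$ is thus strictly decreasing. So *$I_0$ contains at most $n-1$ eigenvalues*, counted with multiplicity.

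### 4.4. Proof of Proposition 4.1

Define numbers $\sigma^\pm_{jk}$ by
$$d_{jk}(\sigma^\pm_{jk})=\varepsilon^{2k}\bigl(\pm A^0_{jk}-\kappa B^0_{jk}\bigr),$$
where $B^0_{11}=0$ in Case III. They are distinct and satisfy $\sigma^\pm_{jk}-k/\rho_j=O(\varepsilon^2/k)$, so they lie in $I_{jk}$. Our target spectrum is
$$0,\qquad\varepsilon s_i\ \ (1\le i<n),\qquad\sigma^\pm_{jk}\ \ (1\le j\le n,\ k\ge1).\tag{4.9}$$
It does not depend on $X$ or $p$.

Put $\beta^\pm_{jk}(p)=b(\sigma^\pm_{jk})\pm|a(\sigma^\pm_{jk})|$. Let $\Psi_\varepsilon:\mathcal B\to\ell^\infty$ have the coordinates
$$\frac{\beta^+_{jk}-\beta^-_{jk}}{2A^0_{jk}}-1,\qquad-\frac{\beta^+_{jk}+\beta^-_{jk}}{2\kappa B^0_{jk}}-1,\qquad\det\nolimits_{Z_0}\bigl(\varepsilon s_i\,(D_0-P_{Z_0}WP_{Z_0})(\varepsilon s_i)\bigr).$$
In Case III, replace the two coordinates with $k=1$ by the single coordinate $\beta^+_{11}/A^0_{11}-1$.

By Lemma 4.3, $|a|$ is holomorphic in $p$, equals $A_{jk}+o(k^{-r})$, and satisfies
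$$|a(\sigma^+_{jk})|-|a(\sigma^-_{jk})|=O(\varepsilon^4k^{-2r})=o(\kappa k^{-2r}).$$
Also $\varepsilon s_iD_0(\varepsilon s_i)=[y_j-s_it_j]$, and $W$ is bounded. Together with the estimates for $b$, this shows that $\Psi_\varepsilon\to\Phi$ uniformly on $\mathcal B$. By Cauchy's estimate, the derivatives converge uniformly on a smaller ball.

Let $Q$ be given by Lemma 4.2. For a real parameter increment $\phi$, consider the map
$$\xi\longmapsto\xi-\Psi_\varepsilon(p_0+\phi+Q\xi)\tag{4.10}$$
on real $\ell^\infty$. With $\Phi$ in place of $\Psi_\varepsilon$ and $\phi=0$, both this map and its derivative vanish at $\xi=0$. Hence (4.10) is a contraction of a small closed ball into itself for all sufficiently small $\varepsilon$ and $\|\phi\|$. The thresholds do not depend on $X$. Its fixed point gives a real zero $p(\phi)\in\mathcal B$ of $\Psi_\varepsilon$, continuous in $\phi$.

In Cases I and II, the equation $\Psi_\varepsilon(p)=0$ says that every number in (4.9) is an eigenvalue. By the count in §4.3, these eigenvalues are simple and there are no others. ∎

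## 5. Proofs of the remaining statements

### 5.1. Changing the topology

Fix a closed conformal surface $X_0$ with coordinate unit discs $U_0,U_1,\dots,U_n$. Assume that their closures are disjoint and that the charts extend past the closures. Put $U=U_1\cup\dots\cup U_n$, and let $o$ be the centre of $U_1$.

For $0<s<1/4$, let $X$ be any closed conformal surface that contains $X_0\setminus\{x\in U_0:|x|\le s\}$ conformally as an open subset. On $U\times U$ define
$$E_X=\bigl(G_X(x,y)+\mathbf 1_{j=j'}\log|x-y|\bigr)^o.$$
This kernel is real, symmetric and harmonic in each variable. The kernel $E_{X_0}$ is bounded.

**Lemma 5.1.** *We have $|E_X-E_{X_0}|\le Cs$, with $C$ independent of $s$ and $X$.*

*Proof.* Fix $y\in U$. Let $g$ be $G_{X_0}(\cdot,y)-G_{X_0}(\cdot,o)$ minus its value at the centre of $U_0$. Choose a cutoff $\chi$ that vanishes on $\{|x|\le3s/2\}\subset U_0$ and equals $1$ outside $\{|x|<2s\}$, with $\nabla^m\chi=O(s^{-m})$. Extend $\chi g$ by zero to $X$.

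The function $\varphi=G_X(\cdot,y)-G_X(\cdot,o)-\chi g$ is smooth on $X$. Its Laplacian has integral zero and is supported in the annulus $s\le|x|\le2s$. There $g$ is harmonic, $g=O(s)$ and $\nabla g=O(1)$, so $\Delta\varphi$ has bounded Euclidean $L^2$ norm.

Let $\bar\varphi$ be the mean of $\varphi$ on the annulus. The Poincaré inequality on the annulus gives
$$\|\nabla\varphi\|_{L^2(X)}^2=-\int(\varphi-\bar\varphi)\Delta\varphi\le Cs\|\nabla\varphi\|_{L^2(X)}.$$
Now $\varphi$ is harmonic on the fixed connected open set $X_0\setminus\{x\in U_0:|x|\le\frac12\}$. Interior estimates give $|\varphi(x)-\varphi(o)|\le Cs$ for $x\in U$. This difference equals $E_X(x,y)-E_{X_0}(x,y)$. ∎

**Proof of Theorem B.** Let $\Sigma$ be a closed surface with $n$ discs removed, and suppose that $\Sigma$ is not a disc. Write the closed surface as $X_0\#Y$. Here $X_0$ is the sphere if $n\ge2$, and is a torus or the projective plane if $n=1$.

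For $n=1$, the number $\gamma$ of $X_0$ is positive. For the torus this follows from (2.2). For the projective plane $\widehat{\mathbb C}/(x\sim-1/\bar x)$ it follows from
$$G\sim-\log|x-y|-\log|1+x\bar y|.$$

Form $X_s$ by replacing the disc $\{|x|<s\}\subset U_0$ with $Y$ minus a disc, and extending the conformal structure smoothly. By Lemma 5.1 and interior estimates, there are $M$ and $s_0$, depending only on $n$, such that $X_s$ is $M$-marked for every $Y$ and every $s<s_0$. Proposition 4.1 gives flat metrics $g_s$ on $\Sigma$ whose spectrum is independent of $X_0$, $Y$ and $s$. ∎

**Proof of the "only if" part of Theorem A.** Suppose that $\Sigma$ is not one of the listed surfaces. Then $Y$ above is not a sphere. The isospectral surfaces $(\Sigma,g_s)$ conformally contain the annuli $s<|x|<1$. The concentric circles in these annuli separate $\Sigma$ and bound no disc, so they are not contractible.

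Suppose that a sequence of these metrics, with $s\to0$, converged modulo diffeomorphisms. Their areas would be bounded, and all non-contractible loops would have length at least some $c>0$. But the Cauchy–Schwarz inequality on the concentric circles gives
$$\operatorname{Area}(\Sigma,g_s)\ge\frac{c^2}{2\pi}\log\frac1s\longrightarrow\infty.$$
So the family is not compact. ∎

### 5.2. Proof of Theorem C

Use Case III. In (4.10), let $\phi$ range over a small ball in the space of coordinates $(v_4,v_6,\dots)\in\ell^\infty$. By Lemma 4.2, these coordinates of $p(\phi)$ are exactly those of $\phi$. Let $\Sigma_\phi$ be the resulting flat disc.

*The discs are isospectral.* The spectrum of $\Sigma_\phi$ consists of $0$, the numbers $\sigma^\pm_{1k}$ for $k\ge2$, the number $\sigma^+_{11}$, and one further eigenvalue in $I_{11}$. By Lemmas 2.1 and 2.2, $\prod_{k\ge1}\sigma_k/\lceil k/2\rceil=1$. So the remaining eigenvalue is also independent of $\phi$.

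*They are convex plane domains.* In the coordinate $\zeta=\varepsilon/x$, the surface $\Sigma_\phi$ is the region bounded by the analytic curve
$$\theta\longmapsto e^{-i\theta}\bigl(1-h(\varepsilon e^{i\theta})\bigr).$$
As $\varepsilon\to0$, this curve tends to the unit-speed circle in $C^\infty$, uniformly in $\phi$.

The flat metric is $|e^\psi d\zeta|^2$. Here $\psi$ is holomorphic, $\operatorname{Im}\psi(0)=0$, and $\operatorname{Re}\psi$ equals minus the logarithm of the speed on the boundary. The function $\psi$ extends holomorphically across the boundary, and tends to $0$ in $C^\infty$ by Schauder estimates.

Hence $\zeta\mapsto\int_0^\zeta e^\psi$ is $C^\infty$-close to the identity. It embeds $\Sigma_\phi$ isometrically as an analytic plane domain that depends continuously on $\phi$. For small $\varepsilon$ these domains lie in the given neighbourhood of the disc and are strictly convex.

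*They are pairwise non-congruent.* An isometry $\Sigma_\phi\to\Sigma_{\tilde\phi}$ acts on $\Gamma$ by $z\mapsto e^{i\beta}z$ or by $z\mapsto e^{i\beta}\bar z$. It therefore extends over the caps to a conformal or anticonformal automorphism of the sphere fixing $x=0$. This automorphism is affine in $1/x$ or in $1/\bar x$.

Since $1/f=1/z-\sum_{m\ge1}h_mz^{m-1}$, comparison of coefficients gives one of the alternatives
$$e^{im\beta}\tilde h_m=h_m\ \text{ for all }m\ge2,\qquad e^{im\beta}\tilde h_m=\bar h_m\ \text{ for all }m\ge2.$$
All the arguments of $h_m$ and $\tilde h_m$ are within $1/10$ of $\pi/2$. The second alternative would put both $e^{2i\beta}$ and $e^{4i\beta}$ within angle $1/5$ of $-1$, which is impossible. The first puts every $e^{im\beta}$, $m\ge2$, within angle $1/5$ of $1$, which forces $e^{i\beta}=1$. Then $\tilde h_m=h_m$ for all $m\ge2$, so $\tilde\phi=\phi$. ∎
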